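\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\JJ}{\mathcal J}
\newcommand{\GG}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\coker}{coker}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

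\title[Symplectic complete intersections]{Symplectic complete intersections are Slodowy slices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a symplectic singularity which is a local complete intersection is, up to a smooth factor, a Slodowy slice in the nilpotent cone of a semisimple Lie algebra. This extends Namikawa's theorem on homogeneous complete intersections to arbitrary germs.
\end{abstract}
\maketitle

\section{Introduction}
All varieties are complex. A normal variety $X$ is \emph{symplectic} if its smooth locus $X_\reg$ carries a symplectic form $\omega$ which extends to a regular $2$-form on a resolution \cite{Be}. The form defines a Poisson bracket on $\OO_X$.

Let $\g$ be a semisimple Lie algebra with nilpotent cone $\NN$. For $e\in\NN$ we denote the Slodowy slice through $e$ by $\cS_e$ and we put $\NN_e=\cS_e\cap\NN$. This is a symplectic variety. It is also a complete intersection, cut out of the affine space $\cS_e$ by the basic invariants of $\g$. We prove that locally there are no other examples.

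\begin{theorem}\label{main} (see \S\ref{sec6} below.)
Let $o$ be a point of a symplectic variety $X$. Then $X$ is a local complete intersection at $o$ if and only if there is a Poisson isomorphism of analytic germs
\[
(X,o)\cong(\NN_e,e)\times(\CC^{2d},0)
\]
for some semisimple Lie algebra $\g$, some $e\in\NN$ and some $d\ge0$. One may choose $\g$ so that its simple factors correspond to the branches of $\Sing X$ at $o$.
\end{theorem}

For surfaces this is the theorem of Brieskorn and Slodowy \cite{Sl}. Beauville showed that the singular locus of a symplectic complete intersection has codimension at most three \cite[Prop.\ 1.4]{Be}. The closest earlier result is due to Namikawa \cite{Na2}: a singular symplectic complete intersection whose equations and symplectic form are homogeneous, all coordinates having weight one, is a nilpotent cone. His proof uses the classification of contact manifolds and depends on the weights being one.

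For general weights the classification problem was taken up, for hypersurfaces, by Lehn, Namikawa, Sorger and van Straten \cite{LNSvS}. They asked whether there are examples besides the Du Val singularities and the slices found in \cite{LNS}. Yamagishi showed that there are no further conical ones in dimension four \cite{Ya1}. Theorem \ref{main} allows any number of equations, and most of our work is needed only when there are at least two. Symplectic singularities are now known to be conical \cite{XZ,Od}, but we do not use this.

\medskip

For surfaces the simply laced Lie algebras suffice. In higher dimension they do not.

\begin{example}
Let $e$ be a minimal nilpotent element of $\mathfrak{sp}_4$. The fourfold $\NN_e$ has transversal singularities of type $A_3$ along a surface, and the monodromy reverses the chain of three exceptional curves. For a slice in a simply laced Lie algebra this monodromy is trivial.
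\end{example}

\begin{corollary}
Let $(X,o)$ be the germ of a symplectic local complete intersection. Then it has a symplectic resolution, and it is a product of germs whose singular loci are irreducible or empty. Its bracket extends to a Poisson bracket on a smooth germ of dimension $\dim T_oX$, in which $X$ is defined by Casimir functions.
\end{corollary}
\begin{proof}
For the first two claims use the Springer resolution and the decomposition of $\g$ into simple factors. For the last one let $\chi:\cS_e\to\CC^\ell$ be given by the basic invariants, and take the preimage of a linear complement to the image of $d\chi_e$.
\end{proof}

Our starting point is an idea of Ooms and Van den Bergh \cite[\S5]{OV}. For a Lie algebra with polynomial invariants and no proper semi-invariants, they place the structure matrix between the Jacobian matrix of the invariants and its transpose. The result is a self-dual complex of length three. If the singular set has codimension three, a depth argument shows that this complex resolves a Cohen--Macaulay module. We form the same complex on a Poisson smoothing of $X$. (For one equation it is the Pfaffian complex of \cite{LNSvS}.) It leads to the following statement about the module $T^1$ of first order deformations.

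\begin{proposition}\label{intro} (see Prop.\ \ref{res} and Prop.\ \ref{gen}.)
Let $X$ be a symplectic local complete intersection. After passing to a suitable affine \'etale neighbourhood of a given singular point,
\begin{enumerate}
\item $T^1$ is a Cohen--Macaulay module of codimension two;
\item $T^1$ is generated by the classes of Poisson deformations.
\end{enumerate}
\end{proposition}

We then argue in the direction opposite to \cite{OV} and recover a Lie algebra. The singularities in codimension two determine $\g$. Outside codimension four they also determine a bundle $\GG$ of Lie algebras with a nilpotent section $\phi$. Using Proposition \ref{intro} we show that $\ad\phi:\GG\to\GG$ is quasi-isomorphic to a map of free modules. As $\ad\phi$ is nilpotent this forces $\GG$ to be free, and $\phi$ becomes a map $X\to\NN$ transversal to the orbits.

\begin{example}
Let $S\subset\CC^3$ be a Du Val surface. The reduced Hilbert scheme of $k$ points on $S$ is an irreducible symplectic variety of dimension $2k$ \cite{CGGS}. The Hilbert scheme is the zero scheme of a section of a rank $k$ bundle on $\operatorname{Hilb}^k(\CC^3)$. Hence it is a reduced local complete intersection wherever $\operatorname{Hilb}^k(\CC^3)$ is smooth, for example at all planar subschemes. By Theorem \ref{main} its singularities at these points are nilpotent Slodowy slices. For $k=2$ this was proved by Yamagishi \cite{Ya2}.
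\end{example}

\section{Preliminaries}\label{sec2}
From now on $X$ is a symplectic local complete intersection of dimension $2n$ and $o\in X$. We write $\sigma:\Omega_X\to T_X$ for the Poisson bivector and $H_u=\{u,-\}$. The sheaf $\Omega_X$ of K\"ahler differentials has projective dimension $\le1$ and is torsion free. A form on $X_\reg$ is called \emph{ambient} if locally on $X$ it comes from a K\"ahler differential form.

Symplectic varieties have rational Gorenstein singularities \cite{Be}. For spaces with rational singularities, forms on the smooth locus can be pulled back functorially along arbitrary morphisms \cite{KS}.

We use the following results of Kaledin \cite[Thms.\ 2.3--2.5]{Ka1}. A symplectic variety has finitely many symplectic leaves, namely the strata given by the iterated singular loci. The normalization of the closure of a leaf is symplectic. Near a point $x$ the variety is the Poisson product of the leaf through $x$ and a \emph{slice} $X_x$. (This also holds analytically, by Weinstein's argument with Hamiltonian flows.) The completion of $X_x$ has a vector field which multiplies its symplectic form by a non-zero constant.

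Let $X^\circ$ be the union of the leaves of codimension $\le2$, and $Z$ the union of those of codimension $\ge6$.

\begin{lemma}\label{small}
Let $p:X'\to X$ be projective, birational and crepant, with $X'$ normal. If $T\subset X'$ is irreducible of codimension $c\le2$, then $p(T)$ has codimension $\le2c$.
\end{lemma}
\begin{proof}
The variety $X'$ is symplectic. Either $T$ meets $X'_\reg$, or it is the closure of a leaf of codimension two. In both cases the pull-back of $\omega$ to $T_\reg$ has generic rank $\ge2n-2c$. By functoriality this form comes from $p(T)$ over a dense open set.
\end{proof}

\begin{lemma}\label{two}
Along a leaf $L$ of codimension four, the embedding codimension $r$ of $X$ is at most two.
\end{lemma}
\begin{proof}
Locally embed $X$ with codimension $r$ in a smooth variety $V$. The equations vanish to order $\ge2$ along $L$. So the blow-up of $L$ has log discrepancy $\le(4+r)-2r$ for the pair $(V,rX)$. The minimal log discrepancies of $X$ and of $(V,rX)$ along $L$ are equal \cite{EM}. If $r\ge3$ there is therefore a divisor over $X$ of discrepancy zero with centre in $L$. Extracting it \cite[Cor.\ 1.4.3]{BCHM} contradicts Lemma \ref{small}.
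\end{proof}

Now let $L$ be a leaf of codimension two, with closure $\Sigma$ and ideal $\p$. Along $L$ there are analytic Poisson charts $S\times M$, where $M$ is a symplectic manifold and $S=\{h(x,y,z)=0\}=\CC^2/\Gamma$ is a Du Val singularity with its quasi-homogeneous equation \cite[Lemma 1.3]{Na1}.

Every Poisson automorphism of the germ $S\times M$ is the composite of a time dependent Hamiltonian flow and a diagram automorphism of $S$. To see this, lift it to $\CC^2\times M$, deform it to its linear part by rescaling, and use that the component group of $N_{\mathrm{SL}_2}(\Gamma)/\Gamma$ is the automorphism group of the Dynkin diagram. So $\pi_1(L)$ acts on the diagram. Let $\Pi$ be its image. We use charts whose transition maps lie in the components given by $\Pi$. Let $\Sigma'$ be the normalization of $\Sigma$ in the corresponding $\Pi$-cover of $L$.

We replace $X$ by an affine \'etale neighbourhood $\Spec A$ of $o$ such that:
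\begin{itemize}
\item $X$ is defined by a regular sequence $f_1,\dots,f_r$ in a smooth affine variety $V$ with trivial tangent bundle;
\item the closure of every leaf contains $o$;
\item every $\Sigma'$ has exactly one point $o'$ above $o$.
\end{itemize}
The last condition can be met because a finite morphism splits \'etale locally according to the points of a given fibre.

Put $T^1=\Ext^1_A(\Omega_A,A)=\coker(df:T_V\otimes A\to A^r)$, with associated sheaf $\cT^1$ and standard generators $\partial_1,\dots,\partial_r$. Vector fields act on $\cT^1$. We call a section \emph{flat} if it is killed by all $H_u$. Let $\JJ$ be the annihilator of $\cT^1$ on $X^\circ$. In a chart we have
\[
\OO/\JJ=J\otimes\OO_M,\qquad J=\CC[x,y,z]/(h_x,h_y,h_z),\qquad \cT^1=(\OO/\JJ)\,\partial_h .
\]
The bracket vanishes on $J$, and the flat sections are the elements of $J\partial_h$.

If $\Pi=1$, let $\g_L$ be the simply laced Lie algebra of the same type as $S$. The case of $A_{2k}$ with $\Pi\ne1$ will be excluded in Corollary \ref{s}. The remaining cases are listed below. In the first three rows $\Pi$ has order two, and in the last row it has order three or six, with $\varepsilon$ a primitive cube root of unity.
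{\small
\[
\begin{array}{l|l|l|l|l|l}
S&h&\text{symmetries}&\text{weights}&\q&\g_L\\ \hline
A_{2k-1},\,k\ge2&xy+z^{2k}&(y,x,-z)&k,k,1&(x,y,z^2)&B_k\\
D_{k+1},\,k\ge3&x^2+y^2z+z^k&(-x,-y,z)&2,1,2&(x,y^2,z)&C_k\\
E_6&x^2+y^3+z^4&(-x,y,-z)&6,4,3&(x,y,z^2)&F_4\\
D_4&x^2+y^3+z^3&(x,\varepsilon y,\varepsilon^2z),\,(-x,z,y)&3,2,2&(x)+(y,z)^2&G_2
\end{array}
\]}%
In each row the leading form of $h$ for the given weights is irreducible, and its weight is one less than the sum of the weights. So the weights define a $\Pi$-invariant divisorial valuation of $S$ of discrepancy zero, and $\q$ is one of its valuation ideals. We obtain a valuation of $X$ of discrepancy zero with centre $\Sigma$, and a valuation ideal of $A$ which we also denote by $\q$. On $L$ the sheaf $\p/\q$ is the flat bundle attached to a representation $\rho$ of $\Pi$ with $\rho^\Pi=0$.

\begin{lemma}\label{basis}
In these cases, and for $\Pi=1$, the space $J^\Pi$ has a basis $c_1,c_2,\dots$ such that each quotient of ideals $(c_1,\dots,c_i)/(c_1,\dots,c_{i-1})$ of $J$ is isomorphic to $J/\p$ or to $J/\q$.
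\end{lemma}
\begin{proof}
Take a basis of invariant monomials and order it by decreasing degree. For $\Pi=1$ the claim is clear. In the four rows the bases are $(z^{2k-2},\dots,z^2,1)$, $(z^{k-1},\dots,z,1)$, $(yz^2,z^2,y,1)$ and $(yz,1)$, and the claim follows by inspection.
\end{proof}

\section{A lower bound for flat functionals}
For $\eta\in\CC^r$ put $f_\eta=\sum_a\eta_af_a$. The dual of the fibre of $T^1$ at $x$ is
\[
K_x=\{\eta\in\CC^r\mid df_\eta(x)=0\},\qquad \eta_a=\eta(\partial_a).
\]
Its dimension is the embedding codimension at $x$. Along a leaf these spaces form a vector bundle $K$. A holomorphic section $\eta$ of $K$ is \emph{flat} if $\eta(H_u\xi)=\{u,\eta(\xi)\}$ for all $u\in A$ and $\xi\in T^1$. The purpose of this section is to show that certain flat sections cannot tend to zero.

\begin{proposition}\label{bound}
Let $\eta$ be a non-zero flat section of $K$, with finitely many branches, on a leaf $L$ of any codimension. Assume one of the following.
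\begin{enumerate}
\item $K$ has rank one.
\item $K$ has rank two and $\eta(s)=0$, where $s\in T^1$ is the class of a first order Poisson deformation and is non-zero in the fibres of $T^1$ at $o$ and along $L$.
\end{enumerate}
Then $\max_a|\eta_a|$ is bounded away from zero near $o$.
\end{proposition}
\begin{proof}
Lift the bracket to a skew biderivation on $V$. For constant $\eta$ we may write
\[
\{f_\eta,-\}=\sum_bf_b\,\theta^b_\eta ,
\]
where the vector fields $\theta^b_\eta$ on $V$ depend linearly on $\eta$. Since $\{f_\eta,f_\eta\}=0$ and the $f_b$ form a regular sequence, we have
\begin{equation}\label{kos}
\theta^b_\eta(f_\eta)=\sum_d\kappa^{bd}_\eta f_d ,
\end{equation}
with $\kappa^{bd}_\eta\in\OO(V)$ skew in $b,d$ and quadratic in $\eta$.

We have $H_u\partial_b=\sum_a\theta^b_a(u)\partial_a$. So for our section $\eta$ flatness means
\begin{equation}\label{flat}
\{u,\eta_b\}=\theta^b_\eta(u)\quad\text{on }L .
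\end{equation}
In particular $\theta^b_\eta$ is tangent to $L$. We claim that also
\begin{equation}\label{quad}
\{\eta_b,\eta_d\}=\kappa^{bd}_\eta\quad\text{on }L .
\end{equation}
Differentiate \eqref{kos} at $x\in L$, for the constant vector $\eta(x)$. Next differentiate the identity $\sum_d\eta_d\,df_d=0$ along $\theta^b_\eta$. We get
\[
\operatorname{Hess}(f_\eta)(\theta^b_\eta,-)=\sum_d\kappa^{bd}_\eta\,df_d,\qquad
\operatorname{Hess}(f_\eta)(\theta^b_\eta,-)=\sum_d\{\eta_b,\eta_d\}\,df_d .
\]
So the difference $\Upsilon$ of the two sides of \eqref{quad} is a skew matrix with rows in $K$. In other words $\Upsilon\in\wedge^2K$. In case (1) this proves the claim.

In case (2) we may shrink $X$ and change the equations so that $s=\partial_r$. The corresponding deformation is the subscheme $f_1=\dots=f_{r-1}=f_r^2=0$ of $V$. It carries a bracket for which $f_r$ is central, and we choose our biderivation to lift that bracket. Then $\theta^r_\eta$ may be taken divisible by $f_r$, and \eqref{kos} shows that $\kappa^{rd}_\eta$ vanishes on $X$. Since $\eta_r=0$, the last row of $\Upsilon$ vanishes. The last coordinate is non-zero on the plane $K$, so $\Upsilon=0$.

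In both cases the line spanned by $\eta$ is given by a morphism $L\to\mathbb P^{r-1}$. Let $Q$ be the normalization of the closure of its graph in $X\times\mathbb P^{r-1}$. It is covered by affine charts $Q_c$, where $\OO(Q_c)$ is the normalization of the algebra generated by $A$ and the ratios $\eta_b/\eta_c$. By \eqref{flat} and \eqref{quad} that algebra is closed under the bracket and under the derivation $\{-,\log\eta_c\}$. Derivations and Poisson brackets extend to normalizations \cite{Ka2}, so both are regular on $Q_c$.

On the other hand $Q$ is proper and birational over the normalization of $\overline L$, which is a symplectic variety. So the symplectic form of $L$ is regular on $Q_\reg$. Contracting it with $\{-,\log\eta_c\}$, we see that $d\log\eta_c$ is regular on the smooth locus of $Q_c$.

The branches of $\eta$ differ by roots of unity. So a power of $\eta_c$ is single valued. It extends holomorphically to $Q$, because $\overline L\setminus L$ has codimension $\ge2$ in $\overline L$. By the above it does not vanish along a divisor of $Q_c$, and hence it has no zeros on $Q_c$. Since the $Q_c$ cover the compact fibre of $Q$ over $o$, the proposition follows.
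\end{proof}

\begin{corollary}\label{s}
There is no leaf of type $A_{2k}$ with $\Pi\ne1$. Every element of $\bigoplus_LJ^\Pi\partial_h$ is the restriction to $X^\circ$ of the Kodaira--Spencer class of a formal Poisson deformation of $X$ over $\CC[[t]]$. If $s\in T^1$ restricts to $\partial_h$ on every leaf of codimension two, then $s$ is non-zero in the fibre of $T^1$ at every point of every $\Sigma$.
\end{corollary}
\begin{proof}
On a leaf of codimension two, $K$ has rank one and $\eta(\partial_h)=1$ defines a flat section. Its components extend to functions on $\Sigma'$. For $A_{2k}$ the diagram automorphism $(y,-x,-z)$ changes the sign of $h=xy+z^{2k+1}$. If it belonged to $\Pi$, then $\eta$ would vanish at the fixed point $o'$, contrary to Proposition \ref{bound}.

So $\Pi$ always fixes $h$, and $\bigoplus_LJ^\Pi\partial_h$ is the space of flat sections of $\cT^1$ on $X^\circ$. For an affine symplectic variety every such section comes from a first order Poisson deformation, and Poisson deformations are unobstructed \cite[Thm.\ 5.1 and its proof]{Na1}. The last claim holds because $\eta(s)=1$ on all of $\Sigma'$.
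\end{proof}

\section{A self-dual resolution}
Fix a formal Poisson deformation whose class $s$ is as in Corollary \ref{s}. Write its coordinate ring as $R=\OO(V)[[t]]/(\tilde f_1,\dots,\tilde f_r)$ and let $\Theta$ be the matrix of its bracket. The analogue of the complex of Ooms and Van den Bergh is
\begin{equation}\label{cx}
0\to R^r\xrightarrow{d\tilde f^*}\Omega_V\otimes R\xrightarrow{\ \Theta\ }T_V\otimes R\xrightarrow{d\tilde f}R^r .
\end{equation}
Put $B=H^0(X^\circ,\OO/\JJ)$.

\begin{proposition}\label{res}
The complex \eqref{cx} is a free resolution of the $R$-module $T^1$. Hence $T^1$ is zero or Cohen--Macaulay of dimension $2n-2$, and $m\mapsto ms$ is an isomorphism $B\cong T^1$.
\end{proposition}
\begin{proof}
The scheme $Y=\Spec R$ is Cohen--Macaulay of dimension $2n+1$. Since $t$ lies in the Jacobson radical, every irreducible closed subset of $Y$ meets $X$ in codimension $\le1$.

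Let $C$ be the support of $\coker d\tilde f$, so that $C\cap X=\Sing X$. At a singular point of $X^\circ$ the class $s$ generates $\cT^1$. Hence the completed local ring of $Y$ is a power series ring in $x,y,z$ and coordinates on $M$, and $t$ is a unit times $h$. As $h$ is quasi-homogeneous, we may absorb the unit in the coordinates. Thus $t\in(h_x,h_y,h_z)$, and $t$ kills $\coker d\tilde f$ at this point. It follows that a component of $C$ which is not contained in $X$ does not meet $X^\circ$, and so has codimension $\ge4$. Therefore $C$ has codimension $\ge3$, and its components of codimension three are the $\Sigma$.

Outside $C$ the matrix $\Theta$ induces a skew form on a bundle of rank $2n$. Its Pfaffian has no zeros, since the closure of its divisor would meet $X$ only in $\Sing X$. So \eqref{cx} is exact outside $C$. It has length three, so by the acyclicity lemma it is a resolution. Its cokernel is then Cohen--Macaulay, and the associated primes are the generic points of the $\Sigma$. Hence the cokernel is killed by $t$ and equals $T^1$. Finally $T^1$ has depth $\ge2$ along $X\setminus X^\circ$, so $T^1=H^0(X^\circ,\cT^1)=Bs$.
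\end{proof}

We will also need the following consequence of exactness at the term $T_V\otimes R$.

\begin{corollary}\label{form}
Let $x$ lie on a leaf of codimension four and let $m\in B$. There is an ambient $1$-form $v$ on the slice $X_x$ such that $\sigma(v)$ and $\{m,-\}$ induce the same derivation of $\OO/\JJ$ on $X_x\setminus\{x\}$.
\end{corollary}
\begin{proof}
Lift multiplication by $m$ on $T^1$ to an endomorphism of \eqref{cx}, and let $\Psi$ be its component on $T_V\otimes R$. Modulo $t$ it preserves $T_X=\ker df$. Define a $2$-form on $X_\reg$ by
\[
2\gamma(u,w)=\omega(\Psi u,w)+\omega(u,\Psi w).
\]
Near a singular point of $X^\circ$ choose a function $\tilde m$ representing $m$. Our endomorphism is homotopic to $\tilde m$ there, so $\Psi-\tilde m=\tau_0\circ d\tilde f+\Theta\circ\tau_1$. It follows that $\gamma-\tilde m\omega$ is, up to sign, the skew part of $\tau_1:T_V\to\Omega_V$. Thus $\gamma-\tilde m\omega$ is ambient.

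Now restrict to $X_x$. As it has dimension four, there is a unique $1$-form $v$ on its smooth locus with $d\gamma=v\wedge\omega$. In a chart $S\times M$ of $X_x$, decompose $v-d\tilde m=v_S+v_M$ according to the two factors. Then
\[
v_S\wedge\omega_M+v_M\wedge\omega_S=d(\gamma-\tilde m\omega)
\]
is ambient, and hence so are both terms on the left. The ambient $2$-forms on $S$ are those in $\JJ\omega_S$. So $v_S$ is ambient and $v_M$ has coefficients in $\JJ$. Therefore $\sigma(v-d\tilde m)$ takes values in $\JJ$, and $v$ is a section of $\Omega_{X_x}$ outside $x$. This section extends over $x$, where $\Omega_{X_x}$ has depth $\ge3$.
\end{proof}

\section{Generation by Poisson deformations}
This section is devoted to the following result.

\begin{proposition}\label{gen}
The $A$-module $T^1$ is generated by $\bigoplus_LJ^\Pi\partial_h$.
\end{proposition}

We need four lemmas. Fix a leaf $L$ of codimension two, with the notation of \S\ref{sec2}. Statements involving $\q$ are to be ignored if $\Pi=1$. In the first lemma we replace the complete intersection by a hypersurface, as is done in \cite{CDMO}.

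\begin{lemma}\label{lift}
The maps $B\to H^0(L,\OO/\p)$ and $B\to H^0(L,\OO/\q)$ are surjective.
\end{lemma}
\begin{proof}
The decreasing filtration of $J$ by degree induces a filtration of $\OO/\JJ$ along $L$. Its first graded piece is $\OO/\p$. The bundle $\p/\q$ is a direct summand of another piece, and the terms of higher degree lie in $\q$. So it is enough to show that every section over $L$ of a graded piece lifts to the corresponding term of the filtration.

Shrinking $X$ once and for all, we may assume that $s=\partial_r$. Consider the function
\[
W=f_r+\sum_{a<r}\eta_af_a\quad\text{on }V\times\CC^{r-1}.
\]
The singular scheme of $W=0$ is $\Spec\operatorname{Sym}(T^1)/(s-1)$. Over $X^\circ$ it projects isomorphically onto $\Spec\OO/\JJ$. In this way we regard $L$ as a subvariety of $V\times\CC^{r-1}$. In suitable analytic coordinates along $L$ we have $W=h(x,y,z)+\sum_{a<r}\zeta_au_a$.

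For $0<\beta<1$ let $(\psi_\beta,F)$ be the corresponding monodromy eigencomponent of the filtered $\mathcal D$-module underlying the nearby cycles of $W$ \cite{Sa1}. The microlocal $V$-filtration is a decreasing filtration of the structure sheaf by ideals $\widetilde{\mathsf V}^\alpha$ such that
\[
\widetilde{\mathsf V}^{p+\beta}/\widetilde{\mathsf V}^{>p+\beta}=\gr^F_p\psi_\beta .
\]
For quasi-homogeneous isolated singularities it is computed in \cite[\S2.2]{Sa3}. The spectrum of $h+\sum\zeta_au_a$ lies in the open interval $(r,r+1)$. It follows that along $L$ the filtration has no jumps $\le r$, that $\widetilde{\mathsf V}^{r+1}$ is the Jacobian ideal, and that the filtration induced on $\OO/\JJ$ is the one by degree. So each of our graded pieces is the restriction to $L$ of some $F_r\psi_\beta$, and this is the lowest Hodge piece along $L$.

Along $L$ the sum of the $\psi_\beta$ is given by a pure variation of Hodge structure. Its monodromy is finite, since it preserves a definite lattice. Its intermediate extension is a direct summand of a weight graded piece of the nearby cycles.

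Let $\Sigma''$ be the normalization of $\Sigma$ in a finite \'etale cover of $L$ which trivializes the variation. It is finite over $V\times\CC^{r-1}$. It has rational singularities, being \'etale in codimension one over a symplectic variety. So the lowest Hodge piece of its intersection complex is $\omega_{\Sigma''}$ \cite{Sa2}. The lowest Hodge piece of our intermediate extension is therefore a direct summand of a sum of copies of the direct image of $\omega_{\Sigma''}$. This sheaf is reflexive and the boundary has codimension $\ge2$, so every section over $L$ extends to it.

Since $V\times\CC^{r-1}$ is affine, the extended section lifts to $F_r\psi_\beta$, and its class in $\gr^F_r\psi_\beta$ lifts to $\widetilde{\mathsf V}^{r+\beta}$. The restriction of this function to $\Spec\OO/\JJ$ is the required lift.
\end{proof}

The next argument is modelled on Broer's proof of the normality of the subregular nilpotent variety \cite{Br}.

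\begin{lemma}\label{depth}
For $\mathfrak a=\p$ or $\q$ we have $A/\mathfrak a=H^0(X\setminus Z,\OO/\mathfrak a)$.
\end{lemma}
\begin{proof}
The ideal $\mathfrak a$ is a valuation ideal of a divisor $\Delta$ of discrepancy zero. By \cite{BCHM} there is a projective crepant morphism $p:X'\to X$ whose only exceptional divisor is $\Delta$, such that $-\Delta$ is $\mathbb Q$-Cartier and $p$-nef. Kawamata--Viehweg vanishing gives $\mathfrak a=Rp_*\OO(-j\Delta)$ for some $j>0$. The sheaf $\OO(-j\Delta)$ is Cohen--Macaulay \cite[Cor.\ 5.25]{KM}, and $p^{-1}(Z)$ has codimension $\ge3$ by Lemma \ref{small}. Hence $H^i_Z(\mathfrak a)=0$ for $i\le2$, and $H^i_Z(A/\mathfrak a)=0$ for $i\le1$.
\end{proof}

\begin{lemma}\label{normal}
$\Sigma$ is normal. Equivalently, $A\to H^0(L,\OO/\p)$ is surjective.
\end{lemma}
\begin{proof}
By Lemma \ref{depth} it suffices to prove normality at a point $x$ of a leaf $L_1$ of codimension four. Let $\nu:\widetilde\Sigma\to\Sigma$ be the normalization. Near a point above $x$ we have $\widetilde\Sigma=D\times L_1$, where $D$ is a symplectic surface germ mapping to $X_x$. Thus $D$ is a finite quotient of $\CC^2$. Let $\mathfrak n$ be its maximal ideal and $E$ its Euler vector field.

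Let $g\in\OO(\widetilde\Sigma)$. By Lemma \ref{lift} and Corollary \ref{form} we can write
\[
dg=db+\sum_ia_i\,db_i\quad\text{on }D_\reg ,
\]
where $b,a_i,b_i$ are functions on $X_x$ and $a_i(x)=0$. Contraction with $E$ gives $E(g-b)\in\mathfrak n^2$. As $E$ is invertible on $\mathfrak n/\mathfrak n^2$, we get $g-b\in\CC+\mathfrak n^2$. So functions on $X_x$ span $\mathfrak n/\mathfrak n^2$, and $\nu$ is an immersion at every point above $x$.

Suppose that there are two such points $x_1\ne x_2$. View elements of $B$ as functions on $\widetilde\Sigma$ and put
\[
\eta(ms)=m(x_1)-m(x_2).
\]
By Proposition \ref{res} and Lemma \ref{lift} this is a non-zero element of $K_x$, and $\eta(s)=0$. By Corollary \ref{s} and Lemma \ref{two}, $K$ has rank two on $L_1$. Moving $x$, $x_1$, $x_2$ continues $\eta$ to a flat section with finitely many branches. As $x$ tends to $o$, both $x_1$ and $x_2$ tend to the unique point above $o$. So $\eta$ tends to zero, which contradicts Proposition \ref{bound}.
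\end{proof}

\begin{lemma}\label{ribbon}
The map $A\to H^0(L,\OO/\q)$ is surjective.
\end{lemma}
\begin{proof}
Put $N=H^0(L,\p/\q)$ and let $N'\subset N$ be the image of $\p$. By Lemma \ref{normal} the cokernel in question is $N/N'$. By Lemma \ref{depth} it suffices to show that it vanishes at a point $x$ of a leaf $L_1$ of codimension four.

Elements of $N$ are $\Pi$-equivariant maps $\Sigma'\to\rho$. Write $D=\Sigma\cap X_x=\CC^2/\Gamma_1$, and let $\widehat N'\subset\widehat N$ be obtained by restricting to the slice and completing. Then $\widehat N$ is the module of $\Gamma_1$-equivariant formal maps $\CC^2\to\rho$. The Euler field $E$ of $\CC^2$ acts on it.

We first show that $E$ preserves $\widehat N'$. In a chart, every vector field is a combination of Hamiltonian fields and the Euler field of $S$, and the latter acts on $\rho$ by a scalar. Hence a vector field on $X_x$, or on its completion, acts on $\widehat N$ as the derivative along its restriction to $D$ plus multiplication by a function. This action preserves $\widehat N'$. So we only have to extend $E$ to the completion of $X_x$. A suitable multiple of Kaledin's vector field from \S\ref{sec2} restricts to $E$ plus a symplectic vector field on $D$. The latter is Hamiltonian, so it extends and can be subtracted.

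Now let $m\in N$. Lift it to $B$ by Lemma \ref{lift} and take $v$ as in Corollary \ref{form}. Then $v$ vanishes on $D_\reg$. Since $\Omega_D$ is torsion free, we can write $v=dp_0+\sum_ip_i\,db_i$ with $p_0,p_i\in\p$. Modulo $\q$ the conclusion of Corollary \ref{form} reads
\[
d(m-p_0)=\sum_ip_i\,db_i ,
\]
an identity of $\rho$-valued forms on $\CC^2$. Contraction with $E$ shows that $E(m)\in\widehat N'$. The image of $N$ is dense in $\widehat N$, so $E(\widehat N)\subset\widehat N'$. Thus $\widehat N'$ contains all elements of $\widehat N$ which vanish at the origin.

Suppose $\widehat N'\ne\widehat N$, and choose $x'\in\Sigma'$ above $x$. By the above there is a linear form $\lambda$ on $\rho$ such that $m\mapsto\lambda(m(x'))$ is non-zero on $N$ and zero on $N'$. Composing it with the surjection $T^1=Bs\to N/N'$ gives a non-zero $\eta\in K_x$ with $\eta(s)=0$. As before $K$ has rank two, and moving $x'$ continues $\eta$ to a flat section on $L_1$ with finitely many branches. It tends to zero at $o$, because $m(o')\in\rho^\Pi=0$ for all $m\in N$. This contradicts Proposition \ref{bound}.
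\end{proof}

\begin{proof}[Proof of Proposition \ref{gen}]
The ring $B$ is a product over the leaves $L$ of codimension two. By Corollary \ref{s}, the elements $c_i$ of Lemma \ref{basis} belong to the factor for $L$. They generate a filtration of $\OO/\JJ$ along $L$ with quotients $(\OO/\p)c_i$ or $(\OO/\q)c_i$. By Lemmas \ref{normal} and \ref{ribbon}, every section of such a quotient lies in $Ac_i$. So the $c_i$ generate this factor of $B$ as an $A$-module, and we conclude by Proposition \ref{res}.
\end{proof}

\section{Construction of the map to the nilpotent cone}\label{sec6}
Put $\g=\bigoplus_L\g_L$. Let $G$ be its adjoint group and let $\chi_1,\dots,\chi_\ell$ be the basic invariants of its simple factors. Theorem \ref{main} will be deduced from the following.

\begin{proposition}\label{smooth}
For some $e\in\NN$ there is a smooth morphism of analytic germs $(X,o)\to(\NN_e,e)$.
\end{proposition}

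In this section $X$ is replaced by a small Stein neighbourhood of $o$, and $j:X^\circ\to X$ is the inclusion. The complement of $X^\circ$ has codimension $\ge4$. By the depth criterion for extending cohomology classes \cite{Sc}, we have $j_*\OO=\OO$, $j_*\Omega_{X^\circ}=\Omega_X$ and
\begin{equation}\label{van}
R^ij_*\OO=0,\qquad H^i(X^\circ,\OO)=0\qquad(i=1,2).
\end{equation}

For each $L$ let $e_L\in\NN$ be subregular in $\g_L$ and regular in the other factors. We use the following results of Slodowy \cite[\S8]{Sl}. The surface $S$ may be identified with $\NN_{e_L}$ in such a way that $\Pi$ is induced by elements of $G$ preserving $\cS_{e_L}$. The Kodaira--Spencer classes of the family $\chi:\cS_{e_L}\to\CC^\ell$ which belong to $\g_L$ form a basis of $J^\Pi\partial_h$, and the others vanish. By \cite[Lemma 1.3]{Na1} we may take the identification to be Poisson.

We also recall the bracket of a slice $\cS$ \cite[\S3]{GG}. For $y\in\cS$ the Killing form gives an isomorphism
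\begin{equation}\label{anchor}
\{\xi\in\g\mid[\xi,y]\in T_y\cS\}\cong T^*_y\cS ,
\end{equation}
under which the Poisson bivector becomes $\xi\mapsto[\xi,y]$, up to sign.

By a \emph{pair} we mean a principal $G$-bundle $P$ with an equivariant map $\mu:P\to\NN$. The \emph{standard pair} on a chart is $P=G\times S\times M$ with $\mu(g,y,m)=\Ad(g)y$. This map $\mu$ is smooth. We glue the standard pairs by means of the regular centralizer, as in the theory of Higgs bundles \cite{DG}.

\begin{lemma}\label{pair}
There is a pair on $X^\circ$ for which $\mu$ is smooth, and which is locally standard along each $L$.
\end{lemma}
\begin{proof}
The centralizer in $G$ of a regular nilpotent element is a vector group $\CC^\ell$. So pairs with values in the regular orbit are the same as $\OO^\ell$-torsors, and for them $\mu$ is smooth. Let $i:X_\reg\to X^\circ$ be the inclusion. On a chart, the standard pair defines a section of $R^1i_*\OO^\ell$.

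These sections agree on overlaps. Indeed, by \eqref{anchor} a Hamiltonian flow on $S\times M$ moves the point $y\in S$ with velocity $[\xi,y]$, where $\xi$ is a holomorphic function with values in $\g$. So it changes the map $S\times M\to\NN$ by conjugation with a $G$-valued function. The same is true for the elements of $\Pi$.

Since $H^2(X^\circ,\OO)=0$, the resulting global section comes from a class in $H^1(X_\reg,\OO^\ell)$. This is a pair on $X_\reg$ which is isomorphic to the standard pair near each point of $L$. The transition functions between these isomorphisms extend over $L$, because $X$ is normal and $G$ is affine. So the pair extends to $X^\circ$.
\end{proof}

\begin{lemma}\label{free}
Let $0\to\OO^\ell\to\cA\to\Omega_{X^\circ}\to0$ be an extension whose $\ell$ classes in $H^0(X^\circ,\cT^1)$ span $\bigoplus_LJ^\Pi\partial_h$. Then $j_*\cA$ is locally free.
\end{lemma}
\begin{proof}
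By \eqref{van}, $j_*\cA$ is an extension of $\Omega_X$ by $\OO^\ell$. So it has projective dimension $\le1$. By Propositions \ref{res} and \ref{gen} its classes generate $\cT^1$. Hence $\mathcal Ext^1(j_*\cA,\OO)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
Take the pair of Lemma \ref{pair}. Let $\GG=P\times^G\g$, identified with its dual by the Killing form. The map $\mu$ is a section $\phi$ of $\GG$, and $\ad\phi$ is nilpotent. The $d\chi_i(\phi)$ define an injection $\OO^\ell\to\GG$, and $\mu^*\Omega_\NN$ descends to $\GG/\OO^\ell$. Let $\EE$ and $\cA$ be the sheaves on $X^\circ$ obtained by descent from $\Omega_P$ and from the relative tangent bundle of $\mu$. Since $P$ is smooth over both $\NN$ and $X^\circ$, there are exact sequences
\begin{equation}\label{E}
0\to\GG/\OO^\ell\to\EE\to\cA^*\to0,\qquad 0\to\Omega_{X^\circ}\to\EE\to\GG\to0 .
\end{equation}

By \eqref{anchor}, in a chart $\cA$ is the restriction of the cotangent bundle of $\cS_{e_L}\times M$, and $\cA\to T_X$ is its Poisson bivector. So the image of this map is $\sigma(\Omega_{X^\circ})\cong\Omega_{X^\circ}$, and its kernel has the basis $d\chi_i(\phi)$. The resulting extension is locally the conormal sequence of $S\times M$ in $\cS_{e_L}\times M$. Its classes are the Kodaira--Spencer classes of $\chi$, so Lemma \ref{free} applies. After shrinking $X$ we may assume that $\cA$ is free.

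Now $\Ext^2(\cA^*,\OO)=0$ by \eqref{van}. Hence the extension $\GG$ of $\GG/\OO^\ell$ by $\OO^\ell$ is the restriction of an extension $\widetilde\EE$ of $\EE$ by $\OO^\ell$. From \eqref{E} we obtain exact sequences
\begin{equation}\label{Et}
0\to\GG\xrightarrow{\alpha}\widetilde\EE\to\cA^*\to0,\qquad
0\to\cA'\to\widetilde\EE\xrightarrow{\beta}\GG\to0,\qquad \beta\alpha=\pm\ad\phi ,
\end{equation}
where $\cA'$ is an extension of $\Omega_{X^\circ}$ by $\OO^\ell$. Locally $\widetilde\EE$ is determined by its restriction to $\GG/\OO^\ell$, because $\cA^*$ is free. So in a chart it is given by the cotangent bundle of $G\times\cS_{e_L}\times M$. Hence $\cA'$ is again locally the conormal sequence, and by Lemma \ref{free} we may assume that it is free.

By \eqref{van}, both $\alpha$ and $\beta$ are surjective on $R^1j_*$. So $\ad\phi$ is surjective on $R^1j_*\GG$. As it is nilpotent, $R^1j_*\GG=0$. Therefore both sequences \eqref{Et} remain exact after applying $j_*$.

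It follows that the kernel and cokernel of $\ad\phi$ on $j_*\GG$ are those of $j_*\cA'\to j_*\cA^*$. So they are coherent. The same then holds for all powers of $\ad\phi$, and hence $j_*\GG$ is coherent. Moreover both $\alpha$ and $\beta$ are injective on $\Tor_1(-,\CC(o))$. Using nilpotency once more we find $\Tor_1(j_*\GG,\CC(o))=0$. Thus $j_*\GG$ is free near $o$.

The Lie bracket extends to $j_*\GG$. Its Killing form is non-degenerate outside codimension four, and hence everywhere. By the rigidity of semisimple Lie algebras, $j_*\GG\cong\g\otimes\OO$ near $o$. So $P$, which is a component of the bundle of Lie algebra isomorphisms $\g\to\GG$, is trivial. Then $\phi$ extends to a map $X\to\NN$. Put $e=\phi(o)$ and extend $\mu$ to $G\times X$.

On $\{1\}\times X$ the sheaf of relative differentials of $\mu$ is the cokernel of $j_*\GG\to j_*\EE=j_*\widetilde\EE/\OO^\ell$. This is $j_*\cA^*$, which is free of rank $k=\dim(G\times X)-\dim\NN$. So $\mu$ and $k$ further functions define a closed embedding of germs $G\times X\to\NN\times\CC^k$. The target is normal and has the same dimension, so the embedding is an isomorphism. Hence $\mu$ is smooth at $(1,o)$.

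Near $e$ the cone $\NN$ is the product of the orbit $Ge$ and $\NN_e$. Let $\pi$ be the second projection. The map $\pi\mu$ is smooth, and its fibre $G\times\phi^{-1}(Ge)$ is smooth over $G$. So $\pi\phi:X\to\NN_e$ is smooth at $o$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
One implication was noted in the introduction. For the other, take the morphism of Proposition \ref{smooth}. Leaves are determined by the iterated singular loci, and $\{e\}$ is a leaf of $\NN_e$. So the fibre over $e$ is the leaf through $o$, and the morphism identifies the slice $X_o$ with $(\NN_e,e)$. By Proposition \ref{res} and Lemma \ref{normal} the branches of $\Sing X$ at $o$ are the $\Sigma$, and these index the simple factors of $\g$.

It remains to show that any two symplectic forms $\omega_0,\omega_1$ on the germ $(\NN_e,e)$ are isomorphic. We use Moser's method, as in \cite[Lemma 1.3]{Na1}. Pull $\omega_1-\omega_0$ back along the contracting action $(\lambda,y)\mapsto\lambda\cdot y$. By \cite{KS} the result is holomorphic on the smooth locus, including $\lambda=0$, and restricts to zero on $\lambda=0$. Integration over $0\le\lambda\le1$ gives $\omega_1-\omega_0=d\vartheta$.

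Put $\omega_t=\omega_0+t\,d\vartheta$. The ratio of the top exterior powers of $\omega_t$ and $\omega_0$ extends to a holomorphic function on the germ. Its value at $e$ is a polynomial in $t$ which does not vanish at $0$ or $1$. Join $0$ to $1$ by a path in $\CC$ avoiding its zeros. Along this path the equation $\iota_{w_t}\omega_t=-\vartheta$ defines vector fields $w_t$. They extend over the singular locus by normality, and they vanish at $e$ because they preserve the iterated singular loci. Their flow carries $\omega_0$ to $\omega_1$.
\end{proof}

\end{document}
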